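\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[hidelinks]{hyperref}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{dfn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\RHom}{RHom}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\cl}{cl}
\DeclareMathOperator{\spe}{sp}
\DeclareMathOperator{\CS}{CS}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\Fq}{\mathbb F_q}
\newcommand{\Ql}{\overline{\mathbb Q}_\ell}
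\newcommand{\bA}{\mathbb A}
\newcommand{\bL}{\mathbb L}
\newcommand{\bH}{\mathbb H}
\newcommand{\Gm}{\mathbb G_m}
\newcommand{\cO}{\mathcal O}
\newcommand{\cR}{\mathcal R}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cG}{\mathcal G}
\newcommand{\cM}{\mathcal M}
\newcommand{\cP}{\mathcal P}
\newcommand{\cX}{\mathcal X}
\newcommand{\fo}{\mathfrak o}
\newcommand{\fg}{\mathfrak g}
\newcommand{\fm}{\mathfrak m}
\newcommand{\fn}{\mathfrak n}
\newcommand{\fa}{\mathfrak a}
\newcommand{\Db}{D^b\mathrm{coh}}

\begin{document}
\title{Integration maps for Hall algebras of\\ Calabi--Yau 3-folds over finite fields}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $X$ be a projective Calabi--Yau 3-fold over a finite field $\Fq$. An \emph{integration map} is a graded algebra morphism from the derived Hall algebra of $X$ to a quantum torus. It assigns weights to complexes of sheaves so that weighted counts of semistable objects obey the quantum wall-crossing formula. Kontsevich and Soibelman conjectured that 3-Calabi--Yau categories over finite fields have integration maps.

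We construct one whenever $q$ is odd and $X$ lifts to characteristic zero, for example for every smooth quintic in odd characteristic. Spherical objects have weight $q^{1/2}$ times a root of unity.

The weights are Frobenius traces on the nearby cycles of the Donaldson--Thomas weights of the lift. No orientation data is assumed. We show that the orientation data needed exists for every projective Calabi--Yau 3-fold over $\Fq$ with $q$ odd, whether or not it lifts.
\end{abstract}

\setcounter{tocdepth}{2}
\tableofcontents

\section{Introduction}\label{s1}

Let $X$ be a \emph{Calabi--Yau $3$-fold} over a finite field $\Fq$, by which we mean a smooth projective 3-fold with a trivialization of its canonical bundle. The groups $\Ext^i(E,F)$ in $\Db(X)$ are finite, and counting extensions makes the vector space on the isomorphism classes $[E]$ into an associative algebra $\mathcal H(X)$, the \emph{derived Hall algebra} of To\"en \cite{Toen}. The Euler form $\chi$ defines a much smaller algebra, the \emph{quantum torus}, with basis $e_a$ for $a\in K_0(X)$ and product $e_ae_b=q^{\chi(a,b)/2}e_{a+b}$.

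An \emph{integration map} is an algebra morphism of the form $[E]\mapsto w(E)e_{\cl(E)}$ from the first to the second. Harder--Narasimhan filtrations give identities in the Hall algebra, and an integration map converts them into wall-crossing formulae for the numbers $\sum_Ew(E)/\lvert\Aut E\rvert$, summed over the semistable objects in a given class. These are the quantum Donaldson--Thomas invariants of $X$.

Kontsevich and Soibelman \cite[\S6]{KoSo} constructed a motivic integration map in characteristic zero, and conjectured that there is an analogue over finite fields. Their construction rests on an `integral identity', since proved \cite{Le,NiPa,Nguy}, and on a compatible system of square roots called \emph{orientation data}. Joyce and Upmeier \cite{JoUp} proved by gauge theory that orientation data exists for projective Calabi--Yau 3-folds over $\C$.

Neither half of this story carries over directly to $\Fq$. The weight of $E$ is the vanishing cycle of a potential $W_E$ on $\Ext^1(E,E)$, and the construction of $W_E$ divides by every integer. Gauge theory is not available. Moreover, over $\Fq$ the vanishing cycle of a quadratic form is a Gauss sum, which depends on its discriminant, so constants which are invisible over $\C$ must be controlled.

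Our main result, Theorem \ref{main}, is that \emph{an integration map exists whenever $q$ is odd and $X$ lifts to a Calabi--Yau $3$-fold in characteristic zero}. There is no lower bound on the characteristic beyond this, and the objects of $\Db(X)$ are not required to lift. At a simple sheaf where the moduli space of the lift is smooth of relative dimension $d$, the weight is $q^{(1-d)/2}$ times a root of unity. This settles the existence part of the conjecture for these 3-folds. Remark \ref{lit}(b) lists what it leaves open.

The proof has three steps. First, in Theorem \ref{orient} we show that orientation data exists on the $\Fq$-points of the moduli stack, for any $X$ with $q$ odd. This uses only Serre duality and linear algebra. Second, in Theorem \ref{charzero} we set up the Kontsevich--Soibelman weights over arbitrary fields of characteristic zero, keeping track of discriminants. Third, in Theorem \ref{special} we take nearby cycles of these weights along the lift. Summing over $\Ext^1(E,F)$ is a hyperbolic localization on a suitable chart of the moduli stack, and by a theorem of Richarz \cite{Rich} this commutes with nearby cycles. Since nearby cycles are local on the special fibre, we never need orientation data in characteristic zero.

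Section \ref{s2} treats orientation data, and \S\ref{s3} discusses weights and their specialization. In \S\ref{s4} we construct the integration map and deduce wall-crossing. Theorems \ref{charzero} and \ref{special} are proved in \S\ref{s5} and \S\ref{s6}.

\section{Orientation data over finite fields}\label{s2}

\subsection{Self-dual complexes and Gauss factors}\label{s21}

Let $L$ be a field of characteristic not 2. For a complex $T$ over $L$ with finite-dimensional total cohomology, write $\det T$ for its determinant line \cite{KnMu}, and
\[
e(T)=\sum\nolimits_{i\le1}(-1)^i\dim H^i(T).
\]
A finite filtration of $T$ by such complexes gives an isomorphism $\det T\cong\det\gr T$. To describe it, replace $T$ by a finite-dimensional filtered model and split the filtration. Then $T$ and $\gr T$ are one graded vector space with two differentials, and the isomorphism is the identity on the determinant of this space. The same description shows that, given two filtrations, we may pass to the associated graded complexes in either order with the same result.

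\begin{dfn}\label{selfdual}
We call $T$ \emph{self-dual} if $H^*(T)$ is given a perfect symmetric pairing $H^i(T)\times H^{3-i}(T)\to L$. A \emph{strict} self-dual complex is a finite-dimensional complex $(H,d)$ with such a pairing on $H$ itself, satisfying $\langle du,v\rangle+(-1)^{|u|}\langle u,dv\rangle=0$. It has a quadratic form $Q(v)=\langle v,dv\rangle$ on $H^1$. For any quadratic form $Q\cong\sum_{j=1}^ra_jx_j^2$ with $a_j\ne0$, possibly in more than $r$ variables, we put $\rank Q=r$ and $\det Q=\prod a_j\in L^\times/L^{\times2}$.

Fix signs $\eta_i=\pm1$ for $i\le1$. For $T$ self-dual, choose a homogeneous basis of $H^{\le1}(T)$. A basis vector $b$ of degree $i$ and its dual vector $b^*$ span a plane with one even and one odd generator. The determinant of the plane is generated by $\eta_i\cdot(\text{even generator})/(\text{odd generator})$. Let $c(T)\in\det T$ be the product of these elements. Their order is immaterial, as the planes have Euler characteristic zero. Changing the basis multiplies $c(T)$ by a square.
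\end{dfn}

\begin{lem}\label{torsion}
The $\eta_i$ can be chosen, independently of $L$, so that every strict self-dual complex satisfies $c(H,0)=\det Q\cdot c(H,d)$ in $\det H$, up to squares.
\end{lem}

\begin{proof}
A complement to the boundaries in the cycles is an orthogonal summand with zero differential. In the remaining summand the boundaries are Lagrangian. Choose an isotropic graded complement $N$ to them. Then $\langle du,v\rangle$ pairs $N^i$ perfectly with $N^{2-i}$. Diagonalize it on $N^1$ and choose dual bases in the other degrees. This splits the summand orthogonally into planes $\langle b,b^*\rangle$ with $|b|=1$ and $db=ab^*$, and blocks $\langle b,db,b',db'\rangle$ with $|b|=i\le0$ and $\langle db,b'\rangle=1$.

The ratio $c(H,0)/c(H,d)$ is multiplicative in orthogonal sums. On a plane it is $\pm\eta_1a$ up to squares, and on a block it is $\pm\eta_i\eta_{i+1}$, with signs depending only on the degrees. Choose $\eta_1,\eta_0,\eta_{-1},\ldots$ in turn to make these $a$ and $1$.
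\end{proof}

We fix these signs from now on.

\begin{dfn}\label{gauss}
Suppose we are given a commutative ring $A$, a homomorphism $\epsilon:L^\times/L^{\times2}\to A^\times$ and a unit $g\in A^\times$. Put $\mathbf q=\epsilon(-1)g^2$ and $g(Q)=\epsilon(\det Q)g^{\rank Q}$. For $T$ self-dual and $0\ne\tau\in\det T$, the \emph{Gauss factor} is
\[
\gamma(T,\tau)=\epsilon\bigl(\tau/c(T)\bigr)\,g^{e(T)}.
\]
It is multiplicative in orthogonal sums. Since $e(H,d)=e(H,0)+\rank Q$, Lemma \ref{torsion} gives
\begin{equation}\label{hess}
\gamma\bigl((H,d),\tau\bigr)=g(Q)\,\gamma\bigl((H,0),\tau\bigr).
\end{equation}
For any complex $V$, the complex $\bH(V)=V\oplus V^\vee[-3]$ is self-dual. For $0\ne\xi\in\det\bH(V)$ put $\gamma^\flat(V,\xi)=\mathbf q^{-e(V)}\gamma(\bH(V),\xi)$.

When $L=\Fq$ we take $A=\C$, we take $\epsilon$ to be the quadratic character, and we take $g$ to be a square root of $\epsilon(-1)q$. Then $\mathbf q=q$.
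\end{dfn}

\begin{lem}\label{hyp}
If $V$ is finite-dimensional then $\gamma^\flat(V,\xi)$ does not depend on the differential of $V$. Hence $\gamma^\flat(V,\xi)=\gamma^\flat(\gr V,\xi)$ for a filtered complex $V$.
\end{lem}

\begin{proof}
Let $r$ be the rank of $d:V^1\to V^2$. The form $Q$ of $\bH(V)$ is hyperbolic of rank $2r$, so $g(Q)=\mathbf q^r$. As $e(V,d)=e(V,0)+r$, the lemma follows from \eqref{hess}.
\end{proof}

\subsection{Existence of orientation data}\label{s22}

\begin{dfn}\label{moves}
Let $X$ be a Calabi--Yau 3-fold over $L$. For $E,F\in\Db(X)$ write
\[
(E,F)_{\le n}=\sum\nolimits_{i\le n}(-1)^i\dim\Ext^i(E,F),
\]
and write $\cl(E)\in K_0(X)$ for the class of $E$. Serre duality makes $T(E)=\RHom(E,E)$ self-dual. Put $D(E)=\det T(E)$ and $\gamma(E,\tau)=\gamma(T(E),\tau)$. There is an orthogonal decomposition
\begin{equation}\label{decomp}
T(E\oplus F)=T(E)\oplus T(F)\oplus\bH(\RHom(E,F)),
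\end{equation}
and the last summand has $e=2(E,F)_{\le1}-\chi(E,F)$.

A \emph{move} from $A$ to $B$ is a short exact sequence $0\to F\to C\to E\to0$ of bounded complexes of vector bundles, together with isomorphisms $A\cong C$ and $B\cong E\oplus F$ in $\Db(X)$. Isomorphisms are the case $F=0$. A move filters the complexes $\RHom(A,G)$, $\RHom(G,A)$ and $T(A)$, and so identifies their determinants with those for $B$. In particular, if $F\to C_\alpha\to E$ is the extension with class $\alpha\in\Ext^1(E,F)$ then
\begin{equation}\label{iota}
D(C_\alpha)\cong D(E\oplus F).
\end{equation}
This also holds in families. We use \eqref{iota} as an identification.

When $L=\Fq$, we define \emph{orientation data} on $X$ to be a choice of $0\ne\tau_E\in D(E)$ for each $E\in\Db(X)$, which is preserved up to squares by every move. This is a version on rational points of the notion in \cite[\S5]{KoSo} and \cite[\S4]{JoUp}, since a square root of a line over $\Fq$ amounts to a generator up to squares.
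\end{dfn}

\begin{thm}\label{orient}
Let $X$ be a Calabi--Yau $3$-fold over $\Fq$ with $q$ odd.
\begin{itemize}
\item[{\bf(a)}] Orientation data exists on $X$.
\item[{\bf(b)}] Given orientation data, there is a function $\rho$ from $K_0(X)$ to the roots of unity such that $u(E)=\rho(\cl E)\gamma(E,\tau_E)$ satisfies
\begin{equation}\label{umult}
u(E\oplus F)=q^{(E,F)_{\le1}-\chi(E,F)/2}\,u(E)u(F).
\end{equation}
\end{itemize}
\end{thm}

\begin{proof}
{\bf(a)} It suffices to show that a closed chain $E=A_0,A_1,\ldots,A_n=E$ of moves and inverse moves acts on $D(E)$ by a square. Moves in the two variables of $\det\RHom(A_i,A_j)$ commute, and a move acts on $D$ as the composite of its actions in the two variables. So the chain acts by $t_1t_2$, where $t_1$ and $t_2$ are its holonomies along the lines $\det\RHom(A_i,E)$ and $\det\RHom(E,A_i)$.

By Serre duality, $t_1t_2$ is the holonomy along the lines $\det\bH(\RHom(A_i,E))$. By Lemma \ref{hyp}, each step of this chain preserves $\gamma^\flat$. Hence $\epsilon(t_1t_2)=1$, and $t_1t_2$ is a square.

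{\bf(b)} The numbers $u_0(E)=q^{-e(T(E))/2}\gamma(E,\tau_E)$ are fourth roots of unity. Put $\beta(A,G)=u_0(A\oplus G)u_0(A)^{-1}u_0(G)^{-1}$. Using \eqref{decomp}, write $\tau_{A\oplus G}=\tau_A\otimes\tau_G\otimes\xi_A$. Then
\[
\beta(A,G)=q^{\chi(A,G)/2}\gamma^\flat(\RHom(A,G),\xi_A).
\]
A move from $A$ to $B$ induces one from $A\oplus G$ to $B\oplus G$ which respects \eqref{decomp}, so it takes $\xi_A$ to $\xi_B$ up to squares. Thus $\beta(A,G)=\beta(B,G)$ by Lemma \ref{hyp}.

Objects modulo moves form a commutative monoid under $\oplus$, in which $E[1]$ is inverse to $E$. This monoid is therefore $K_0(X)$. So $\beta$ is a function on $K_0(X)^2$, and from its definition it is a symmetric 2-cocycle. The group of roots of unity is divisible, so the abelian extension defined by $\beta$ splits. That is, $\beta(a,b)=\rho(a)\rho(b)\rho(a+b)^{-1}$ for some $\rho$, which gives \eqref{umult}.
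\end{proof}

The use of the symmetry between the two variables in (a) is modelled on the argument of Nekrasov and Okounkov \cite[\S6]{NeOk}, as presented in \cite[\S3.2]{JoUp}.

\section{Donaldson--Thomas weights and specialization}\label{s3}

\subsection{Background on monodromic classes}\label{s31}

We use the $\ell$-adic form of the coefficient rings of Denef and Loeser \cite{DeLo2}.

\begin{rem}\label{ring}
{\bf(a)} Let $S$ be a scheme of finite type over a field of characteristic zero. Take the Grothendieck group of constructible $\Ql$-sheaves on $\bA^1\times S$, modulo pullbacks from $S$. It is a commutative ring under additive convolution with compact supports, and an algebra over the Grothendieck ring of sheaves on $S$. An $S$-scheme $V$ of finite type with a function $f$ has a class $[V,f]$, the compactly supported direct image of $\Ql$ under $V\to\bA^1\times S$. Then $[V,f][V',f']=[V\times_SV',f+f']$ and $[\bA^1,x]=0$, and $\bL=[\bA^1,0]$ is invertible.
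\smallskip

\noindent{\bf(b)} Let $\cF$ be a sheaf on $S$ with an action of $\mu_n$. Twisting by the $\mu_n$-torsor $t\mapsto t^n$ gives a sheaf on $\Gm\times S$, which we extend by zero. This embeds the Grothendieck group of sheaves with an action of $\hat\mu=\varprojlim\mu_n$ through a finite quotient as a subring $\cR(S)$. It contains $[V,f]$ whenever $f$ is homogeneous of nonzero weight for a $\Gm$-action on $V$ over $S$. The product of $[\cF]$ and $[\cG]$ is obtained by tensoring $\cF\otimes\cG$ with a fixed virtual Galois representation, the cohomology of the Fermat curves in \cite{DeLo2}, and taking invariants under $\mu_n\times\mu_n$.
\smallskip

\noindent{\bf(c)} The rings $\cR(S)$ have pullbacks, and pushforwards $f_!$ which commute with base change. We write $\cR(L)=\cR(\Spec L)$, and $\int_S$ for pushforward to the ground field. Two classes are equal if they agree in $\cR(\kappa(x))$ for every scheme point $x\in S$. This follows by Noetherian induction, since a lisse sheaf on a normal variety is determined at the generic point.
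\smallskip

\noindent{\bf(d)} For a unit $a$ on $S$, let $\epsilon(a)$ be the scalar given by the Kummer sheaf of $\sqrt a$. Put $g=[\bA^1,x^2]$. Then $[\bA^1,ax^2]=\epsilon(a)g$, and $\epsilon(-1)g^2=[\bA^2,xy]=\bL$. Over a field $L$ of characteristic zero we use these choices in Definition \ref{gauss}, with $A=\cR(L)$ and $\mathbf q=\bL$.
\end{rem}

\subsection{Weights in characteristic zero}\label{s32}

The next theorem is in substance due to Kontsevich and Soibelman \cite[\S\S4--6]{KoSo}. We need it over fields which are not algebraically closed, with exact discriminants, so we give a proof in \S\ref{s5}.

\begin{thm}\label{charzero}
Let $X_K$ be a Calabi--Yau $3$-fold over a field $K$ of characteristic zero. For every field $L\supset K$ and every isomorphism class of objects $E\in\Db(X_L)$ there is a class $\phi(E)\in\cR(L)$, compatible with field extension, such that $\Phi(E,\tau)=\gamma(E,\tau)\phi(E)$ has the following properties.
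\begin{itemize}
\item[{\bf(a)}] Let $S$ be of finite type over $K$, let $\cE$ be a perfect complex on $X_K\times S$, and let $\tau$ generate the line bundle $D(\cE)$. Then there is a unique $\Phi(\cE,\tau)\in\cR(S)$ with value $\Phi(\cE_x,\tau_x)$ at each $x\in S$.
\item[{\bf(b)}] For $E,F\in\Db(X_L)$ and $0\ne\tau\in D(E\oplus F)$,
\begin{equation}\label{ks0}
\int_{\alpha\in\Ext^1(E,F)}\Phi(C_\alpha,\tau)=\bL^{\dim\Ext^1(E,F)}\,\gamma(E\oplus F,\tau)\,\phi(E)\phi(F).
\end{equation}
\item[{\bf(c)}] If the deformations of $E$ are unobstructed then $\phi(E)=1$.
\end{itemize}
\end{thm}

\subsection{Specialization to the residue field}\label{s33}

Let $\fo$ be a complete discrete valuation ring with residue field $\Fq$, for $q$ odd, and fraction field $K$ of characteristic zero. Take $\ell$ prime to $q$, and identify $\Ql$ with $\C$.

\begin{prop}\label{sp}
There are additive maps $\spe_s:\cR(S_K)\to\C$, for all $\fo$-schemes $S$ of finite type and all $s\in S(\Fq)$, with the following properties.
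\begin{itemize}
\item[{\bf(a)}] If $f$ is smooth then $\spe_s\circ f^*=\spe_{f(s)}$.
\item[{\bf(b)}] $\spe_{(s,s')}(A\boxtimes A')=\spe_s(A)\spe_{s'}(A')$. For $S=\Spec\fo$ we get a ring morphism $\spe:\cR(K)\to\C$ with $\spe(\bL)=q$.
\item[{\bf(c)}] If $a$ is a unit on $S$ then $\spe_s(\epsilon(a)A)=\epsilon(a(s))\spe_s(A)$.
\item[{\bf(d)}] Let $S$ be affine with a $\Gm$-action, with fixed locus $S^0$, attractor $S^+\subset S$ and limit map $\pi:S^+\to S^0$. If $A\in\cR(S_K)$ is a combination of $\Gm$-equivariant sheaves and $s\in S^0(\Fq)$, then
\[
\spe_s\bigl(\pi_!(A|_{S^+_K})\bigr)=\sum\nolimits_{z\in\pi^{-1}(s)(\Fq)}\spe_z(A),
\]
where the left side is computed on $S^0$ and the right side on $S$.
\end{itemize}
\end{prop}

\begin{proof}
Taking the stalk at $s$ of the nearby cycles of a sheaf with $\hat\mu$-action defines a map $\Psi_s:\cR(S_K)\to\cR(K)$, compatible with smooth pullback. It is multiplicative on external products, by Remark \ref{ring}(b) and the K\"unneth formula for nearby cycles \cite[Th.~4.7]{Illu}.

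Choose $\sigma\in\Gal(\bar K/K)$ lifting the geometric Frobenius. Elements of $\cR(K)\otimes\C$ are combinations of representations of $\hat\mu(\bar K)\rtimes\Gal(\bar K/K)$. Let $I$ be the subspace of those whose character vanishes on the coset $\hat\mu(\bar K)\sigma$. By Remark \ref{ring}(b), the character of a product on this coset is a bilinear function of the characters of its factors on this coset. So $I$ is an ideal. The quotient by $I$ is nonzero, and is a union of finite-dimensional $\C$-algebras, one for each $\mu_n$. Hence it has a $\C$-algebra morphism to $\C$. This defines $\spe$, and we set $\spe_s=\spe\circ\Psi_s$.

Modulo $I$, a Galois representation acts as the scalar given by the trace of $\sigma$. Parts (a)--(c) follow, where for (c) we note that the Kummer sheaf of $\sqrt a$ is lisse on $S$, as $q$ is odd.

Richarz \cite[Corollary to Th.~B]{Rich}, extending Braden \cite{Brad}, proves that on $\Gm$-equivariant complexes the functor $\pi_!(-|_{S^+})$ commutes with nearby cycles, naturally and compatibly with the Galois action. Apply the Grothendieck trace formula on $\pi^{-1}(s)$ to each element of $\hat\mu(\bar K)\sigma$. This shows that $\Psi_s(\pi_!(A|_{S_K^+}))\equiv\sum_z\Psi_z(A)$ modulo $I$, which gives (d).
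\end{proof}

By (b) and (c) we have $\spe(g)^2=\epsilon(-1)q$. From now on we use $\spe(g)$ as the number $g$ in the Gauss factors over $\Fq$.

\section{Calabi--Yau 3-folds and integration maps}\label{s4}

\subsection{Existence of integration maps}\label{s41}

\begin{dfn}\label{hall}
Let $X$ be a Calabi--Yau 3-fold over $\Fq$. The \emph{derived Hall algebra} $\mathcal H(X)$ \cite{Toen}, \cite[\S6]{KoSo} is the $\C$-vector space on the isomorphism classes in $\Db(X)$, with unit $[0]$ and product
\[
[F]*[E]=q^{-(E,F)_{\le0}}\sum\nolimits_{\alpha\in\Ext^1(E,F)}[C_\alpha].
\]
The \emph{quantum torus} $\mathcal T(X)$ has basis $e_a$ for $a\in K_0(X)$, with $e_ae_b=q^{\chi(a,b)/2}e_{a+b}$.

A \emph{lift} of $X$ is a smooth projective scheme $\cX$ over a ring $\fo$ as in \S\ref{s33}, with trivialized relative canonical bundle and with special fibre $X$. Every smooth Calabi--Yau complete intersection in a product of projective spaces has one, obtained by lifting its equations. We write $\cM$ for the moduli stack of perfect complexes on $\cX$. It is a higher Artin stack, locally of finite type over $\fo$ \cite{ToVa}.

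We call $E\in\Db(X)$ \emph{regular} if $\Ext^{<0}(E,E)=0$, $\Hom(E,E)=\Fq$, and $\cM$ is smooth over $\fo$ at $E$. A \emph{spherical} object, one with $\Ext^*(E,E)\cong H^*(S^3,\Fq)$, is regular, because its obstruction space $\Ext^2(E,E)$ vanishes.
\end{dfn}

The following theorem is proved in \S\ref{s6}, using Theorem \ref{charzero} and Proposition \ref{sp}.

\begin{thm}\label{special}
Suppose that $q$ is odd and $X$ has a lift. Then there is a function $\psi$ from isomorphism classes in $\Db(X)$ to $\C$, equal to $1$ on the zero object and on regular objects, such that for all $E,F$ and $0\ne\tau\in D(E\oplus F)$,
\begin{equation}\label{ksq}
\sum_{\alpha\in\Ext^1(E,F)}\gamma(C_\alpha,\tau)\psi(C_\alpha)=q^{\dim\Ext^1(E,F)}\,\gamma(E\oplus F,\tau)\,\psi(E)\psi(F).
\end{equation}
\end{thm}

Together with Theorem \ref{orient}, this gives our main result.

\begin{thm}\label{main}
Let $X$ be a Calabi--Yau $3$-fold over $\Fq$, with $q$ odd, which has a lift to characteristic zero. Then there is a morphism of unital algebras
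\[
\mathcal H(X)\longrightarrow\mathcal T(X),\qquad[E]\longmapsto w(E)\,e_{\cl(E)},
\]
such that for each regular object $E$, the weight $w(E)$ is $q^{(1-\dim\Ext^1(E,E))/2}$ times a root of unity. In particular, spherical objects have weight $q^{1/2}$ times a root of unity.
\end{thm}

\begin{proof}
Take $\tau_E,\rho,u$ from Theorem \ref{orient}, and put $w(E)=u(E)\psi(E)$. In \eqref{ksq} let $\tau=\tau_{E\oplus F}$. Under \eqref{iota} this agrees with $\tau_{C_\alpha}$ up to squares, and $\cl(C_\alpha)=\cl(E\oplus F)$. Multiplying by $\rho(\cl(E\oplus F))$ and using \eqref{umult} gives
\[
\sum\nolimits_\alpha w(C_\alpha)=q^{\dim\Ext^1(E,F)}u(E\oplus F)\psi(E)\psi(F)=q^{(E,F)_{\le0}-\chi(E,F)/2}w(E)w(F).
\]
Since $\chi(F,E)=-\chi(E,F)$, this says that the map preserves products. Equation \eqref{umult} gives $u(0)=1$, so $w(0)=1$. If $E$ is regular then $w(E)=u(E)$ is $q^{e(T(E))/2}$ times a root of unity, and $e(T(E))=1-\dim\Ext^1(E,E)$.
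\end{proof}

\begin{rem}\label{lit}
{\bf(a)} We compare this with earlier work. Over finite fields, Reineke \cite{Rein} constructed integration maps for representations of quivers without relations, and Mozgovoy \cite{Mozg} for an equivariant Hall algebra attached to a quiver with a suitably homogeneous potential. Keller, Yang and Zhou \cite{KYZ} computed the derived Hall algebra generated by one spherical object. We know of no earlier construction for the derived category of a projective Calabi--Yau 3-fold over a finite field.

Over $\C$, Joyce and Song \cite{JoSo} constructed the semiclassical limit of the integration map; see Bridgeland \cite{Brid2} for a survey. The motivic map is due to Kontsevich and Soibelman \cite{KoSo}, with orientation data supplied by Joyce and Upmeier \cite{JoUp}. Bu \cite{Bu} proved an integral identity for $(-1)$-shifted symplectic stacks. Kinjo, Park and Safronov \cite{KPS} and Descombes \cite{Desc} proved versions for perverse sheaves, in which hyperbolic localization is the main tool, as it is in \S\ref{s6}.
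\smallskip

\noindent{\bf(b)} Theorem \ref{main} is not the whole conjecture of \cite{KoSo}. It does not cover characteristic 2, 3-folds with no lift, or abstract 3-Calabi--Yau categories. Our weights lie in $\C$, and we do not claim that they lie in $\mathbb Q(q^{1/2})$, or that the roots of unity attached to spherical objects can all be made equal to 1. We also do not claim that $w$ is independent of the lift or of the choices made in Proposition \ref{sp}.
\end{rem}

\subsection{Quantum Donaldson--Thomas invariants}\label{s42}

Let $X$ and $w$ be as in Theorem \ref{main}. Let $\Gamma$ be the numerical Grothendieck group of $X$. In this subsection we take classes in $\Gamma$, and use the quantum torus of $\Gamma$, which is a quotient of $\mathcal T(X)$.

Consider a Bridgeland stability condition \cite{Brid1} with slicing $\cP$, and an interval $I$ of length less than 1. Call $\cP(I)$ \emph{finitary} if each $a\in\Gamma$ is the class of only finitely many isomorphism classes in $\cP(I)$. Then for each interval $J\subset I$ we define the \emph{quantum Donaldson--Thomas series}
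\[
A_J=\sum\nolimits_{[E]\in\cP(J)}\frac{w(E)}{\lvert\Aut E\rvert}\,e_{\cl(E)}.
\]
Such series can be multiplied, since an object has only finitely many direct summands up to isomorphism.

\begin{cor}\label{wall}
Suppose $\cP(I)$ is finitary. If $I=I_1\sqcup I_2$ with $I_1$ above $I_2$, then $A_I=A_{I_1}A_{I_2}$. More generally,
\[
A_I=\prod\nolimits_{t\in I}A_{\{t\}},\qquad\text{in order of decreasing $t$.}
\]
Thus the ordered product is unchanged by any change of stability condition which preserves the category $\cP(I)$.
\end{cor}

\begin{proof}
The category $\cP(I)$ is closed under extensions in the heart of a t-structure, so it has no negative Ext groups. Therefore the elements $[E]/\lvert\Aut E\rvert$ multiply as in the Ringel--Hall algebra, by counting subobjects. Existence and uniqueness of Harder--Narasimhan filtrations give both identities for the series $\sum[E]/\lvert\Aut E\rvert$. They involve finitely many terms in each class, so we may apply Theorem \ref{main}.
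\end{proof}

\section{Proof of Theorem \ref{charzero}}\label{s5}

We first define vanishing cycles of formal functions using arcs, following Denef and Loeser \cite{DeLo2}. We then apply this to potentials constructed from the Chern--Simons functional. All fields in this section have characteristic zero.

\subsection{Vanishing cycles of formal functions}\label{s51}

Call a sequence $(a_n)_{n\ge1}$ in a commutative ring \emph{recurrent} if it satisfies a linear recurrence whose first and last coefficients are units. It then extends backwards uniquely, and we call $a_0$ its \emph{value at zero}. By the Cayley--Hamilton theorem, recurrent sequences form a ring under termwise operations, and the value at zero is a ring morphism.

We use one standard fact about lattice points (see \cite[\S2]{GLM}). Let $\Pi\subset\R^r$ be a finite disjoint union of bounded, relatively open rational polytopes, and let $l$ be an integral linear form. Then
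\begin{equation}\label{ehr}
n\longmapsto\sum\nolimits_{k\in n\Pi\cap\Z^r}\bL^{l(k)}\quad\text{is recurrent, with value $\chi_c(\Pi)$ at zero,}
\end{equation}
where $\chi_c$ is the compactly supported Euler characteristic.

\begin{dfn}\label{phiW}
Let $W\in L[[u_1,\ldots,u_d]]$ with $W(0)=0$. For an arc $u(t)$ write $W_n$ for the coefficient of $t^n$ in $W(u(t))$. It has weight $n$ under rescaling of $t$. Put
\[
I_n(W)=\bL^{-nd}\bigl[(tL[t]/t^{n+1})^d,\,W_n\bigr]\in\cR(L).
\]
We think of this as an integral $\int\mathrm e(W_n)$ over the arcs centred at $0$, which have total volume 1. We show next that $I_n(W)$ is recurrent, and we define $\phi(W)$ to be its value at zero.
\end{dfn}

More generally, let $B$ be a smooth affine variety, let $0\ne W\in\cO(B)[[u]]$ vanish on $B=\{u=0\}$, and let $\fa\subset\cO(B)[[u]]$ be a nonzero ideal. Integrals over arcs centred on $B$ give classes in $\cR(B)$. The ring $\cO(B)[[u]]$ is regular and excellent. So by \cite{Temk} the ideal $W\fa$ has a log resolution which is an isomorphism away from its zero locus. Let $E_i$ be the components of the resulting divisor, and let $N_i$, $M_i$ and $\nu_i-1$ be the multiplicities along $E_i$ of $W$, of $\fa$ and of the Jacobian. Then $N_i+M_i>0$.

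For a set $J$ of indices, consider the points over $B$ which lie on exactly the $E_i$ with $i\in J$. Let $U_J$ be the product of the punctured normal bundles of these $E_i$ over this locus, and let $W_J$ be the leading coefficient of $W$, a function on $U_J$. The change of variables formula \cite{DeLo1} gives
\begin{equation}\label{res}
\int_{\ord\fa=m}\bigl(\mathrm e(W_n)-1\bigr)=\sum_J\Bigl([U_J,W_J]\sum_{\substack{N\cdot k=n\\ M\cdot k=m}}\bL^{-\nu\cdot k}-[U_J,0]\sum_{\substack{N\cdot k\le n\\ M\cdot k=m}}\bL^{-\nu\cdot k}\Bigr)
\end{equation}
in $\cR(B)$, where $k$ runs over $\Z_{>0}^J$. The proof of that formula uses only the schemes of jets centred on $B$ and on its preimage. These are of finite type, so it applies in our formal setting; compare \cite{Nica,Nguy}.

To obtain \eqref{res}, note that the arcs with orders of contact $k$ have volume $[U_J,0]\bL^{-\nu\cdot k}$. On them $W_n=0$ if $N\cdot k>n$, and $W_n=W_J$ if $N\cdot k=n$. If $N\cdot k<n$, choose $i\in J$ with $N_i>0$, which is possible as $W$ vanishes on $B$. Then $W_n$ is an affine function, with nonzero slope, of the coefficient of $t^{k_i+n-N\cdot k}$ in the equation of $E_i$. So $\mathrm e(W_n)$ integrates to zero.

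Taking $\fa=(1)$ and $m=0$ in \eqref{res} and using \eqref{ehr} shows that $I_n(W)$ is recurrent, as a sequence in $\cR(B)$. For $W=0$ this is trivial.

\begin{lem}\label{van}
{\bf(a)} The class $\phi(W)$ is invariant under formal changes of coordinates. We have $\phi(W(u)+W'(u'))=\phi(W)\phi(W')$, and $\phi(Q)=g(Q)$ for a quadratic form $Q$. In particular $\phi(0)=1$.
\smallskip

\noindent{\bf(b)} Let $Z$ be a smooth affine variety, and let $W\in\cO(Z)[[u]]$ vanish on $Z$. Then on a dense open subset of $Z$ there is a class whose value at each point $z$ is $\phi(W_z)$, where $W_z\in\kappa(z)[[u]]$.
\smallskip

\noindent{\bf(c)} Let $W\in L[y][[x,z]]$ have weight zero, where the tuples $x,y,z$ have weights $0,1,-1$, and let $W(0)=0$. Let $d_+$ be the number of variables $y$. Then
\[
\int_{\alpha\in\bA^{d_+}}\phi\bigl(W(x,\alpha+y,z)\bigr)=\bL^{d_+}\phi\bigl(W(x,0,0)\bigr).
\]
\end{lem}

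Part (c) is the integral identity of \cite{KoSo}; see \cite{Le,NiPa,Nguy} for motivic versions.

\begin{proof}
{\bf(a)} The first two claims hold for each $I_n$, and $I_n(0)=1$. For $W=au^2$, equations \eqref{res} and \eqref{ehr} give $\phi(W)=1+[\Gm,au^2]=\epsilon(a)g$, since $\chi_c((0,\frac12])=0$.

{\bf(b)} We may suppose $W\ne0$. Take a resolution as above with $B=Z$ and $\fa=(1)$. The preimage of $Z$ is proper over $Z$. At its points over the generic point of $Z$, the resolution and the intersections of the $E_i$ are formally smooth over $Z$, since they are regular and the characteristic is zero. By the Jacobian criterion this holds along the whole preimage after shrinking $Z$. The resolution then restricts to a log resolution of every $W_z$, with the same $N_i$ and $\nu_i$. So \eqref{res} expresses all the $\phi(W_z)-1$ as the values of one integer combination of the classes $[U_J,W_J]$ and $[U_J,0]$.

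{\bf(c)} Write $W^0=W(x,0,0)$, and let $d_-$ be the number of variables $z$. We may assume $d_\pm>0$, as otherwise $W=W^0$. Let $\Delta_n$ be the integral of $\mathrm e(W_n)-\mathrm e(W^0_n)$ over all arcs centred on $B=\{x=z=0\}$. We must show that $\Delta_n$ has value $0$ at zero.

Let $\Delta_n(a,b)$ be the contribution of the arcs with $\ord y=a\ge0$ and $\ord z=b\ge1$. Since $W-W^0\in(y)(z)$, only $a+b\le n$ contributes. The substitution $(y,z)\mapsto(t^{-a}y,t^az)$ preserves $W$ and $W^0$, so $\Delta_n(a,b)=\bL^{a(d_--d_+)}\Delta_n(0,a+b)$. Hence
\[
\Delta_n=\sum_{m=1}^n\sum_{a=0}^{m-1}\bL^{a(d_--d_+)}\Delta_n(0,m).
\]
Compute $\Delta_n(0,m)$ by applying \eqref{res} to $W$ and to $W^0$, with $\fa=(z)$, and integrating over $B\setminus\{0\}$. This writes $\Delta_n$ as a fixed linear combination of sums \eqref{ehr} over the bounded sets
\[
\Pi=\bigl\{(k,a)\in\R_{>0}^J\times\R:\ N\cdot k\le1,\ \ M\cdot k\le1,\ \ 0\le a<M\cdot k\bigr\}
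\]
and their subsets $\{N\cdot k=1\}$. The nonempty fibres of $(k,a)\mapsto k$ are half-open intervals, so all these sets have $\chi_c=0$.
\end{proof}

\subsection{Potentials}\label{s52}

Fix a finite affine cover of $X_K$. For a $K$-algebra $R$ and a bounded complex $P$ of vector bundles on $X_R$, let $\fg=\fg(P)$ be the Thom--Whitney totalization \cite{Nava} of the ordered \v Cech complex of $\mathcal End(P)$. It is a dg algebra computing $\RHom(P,P)$, it is a bounded complex of projective $R$-modules, and it commutes with base change. Its Maurer--Cartan elements modulo gauge describe the deformations of $P$.

The supertrace maps $\fg$ to the graded commutative algebra $\fg(\cO)$. Composing with a fixed chain-level representative of the trace $H^3(X_K,\cO)\cong H^3(X_K,K_X)\to K$ gives a map $\int:\fg^3\to R$. It kills boundaries and graded commutators, and $\int ab$ induces the Serre pairing. For $a\in\fg^1$ put
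\[
\CS(a)=\int\bigl(a\,da+\tfrac23a^3\bigr),\qquad\Omega(a)=da+a^2.
\]
The first variation of $\CS$ is $2\int\delta a\cdot\Omega(a)$. It follows that $\CS$ is invariant under formal gauge transformations. It also follows that if $\Omega(a)\equiv0$ modulo an ideal $J$, then $\CS(a)$ modulo $J^2$ depends only on the gauge class of $a$ modulo $J$. This is a formal version of Joyce's d-critical structure \cite{Joyc}.

\begin{dfn}\label{pot}
Let $P$ represent $E\in\Db(X_L)$. A \emph{potential} for $E$ is a series $W\in\fm^2\subset L[[u]]$, with Jacobian ideal $J$ say, for which there exists $a\in\fg^1\hat\otimes\,\fm$ such that $a$ modulo $J$ is a versal solution of $\Omega(a)=0$, and $W\equiv\CS(a)$ modulo $J^2$. If $Q$ is the quadratic part of $W$, we put
\[
\phi(E)=g(Q)^{-1}\phi(W).
\]
\end{dfn}

\begin{lem}\label{indep}
The class $\phi(E)$ is independent of $W$ and of $P$.
\end{lem}

\begin{proof}
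By the splitting lemma, $W=W'(u')+Q(u'')$ in suitable coordinates, with $W'\in\fm^3$ and $Q$ nondegenerate. Setting $u''=0$ shows that $W'$ is a potential. So by Lemma \ref{van}(a) it suffices to compare two potentials $W_1,W_2$ of order at least 3.

Any two versal deformations become isomorphic after adding free variables, which does not change $\phi$. The Jacobian ideals lie in $\fm^2$, so the isomorphism lifts to the power series rings. We may thus assume that $W_1,W_2\in L[[u]]$ have the same Jacobian ideal $J$, and that $W_2-W_1=\sum h_{ij}\partial_iW_1\partial_jW_1$. Put $v_i=\sum_jc_{ij}\partial_jW_1$. By Taylor's formula, $W_1(u+v)=W_2(u)$ follows from a matrix equation $c+c^{\rm t}S(u,v)c=h$, where $S$ has entries in $\fm$. This can be solved by iteration. Since $v\in\fm^2$, the two potentials differ by a change of coordinates.

Now let $P\to P'$ be a quasi-isomorphism, with cone $C$. Let $\mathfrak h\subset\fg(C)$ be the subalgebra preserving $P'$. Its projections to $\fg(P)$ and $\fg(P')$ are quasi-isomorphisms, so they identify the three deformation functors. If $b\in\mathfrak h^1\hat\otimes\,\fm$ has images $a$ and $a'$, then $\CS(b)=\CS(a')-\CS(a)$. If $\Omega(b)\equiv0$ modulo $J$, then $b$ is gauge trivial modulo $J$ in the acyclic algebra $\fg(C)$, so $\CS(b)\in J^2$. Hence $P$ and $P'$ have the same potentials.
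\end{proof}

We now construct potentials. Suppose $H=H^*(\fg)$ is free over $R$. Choose chain maps $i:H\to\fg$ and $p:\fg\to H$ and a homotopy $h$, with $pi=1$, $1-ip=dh+hd$ and $h^2=hi=ph=0$. Let $u$ be coordinates on $H^1$, and define formal series by
\begin{equation}\label{kur}
a(u)=i(u)-h\bigl(a(u)^2\bigr),\qquad\kappa(u)=p\bigl(a(u)^2\bigr),\qquad W(u)=\CS(a(u)).
\end{equation}
Then $\Omega(a)=i(\kappa)+h[\Omega(a),a]$. Iterating this and using the first variation of $\CS$ gives
\begin{equation}\label{jac}
\partial_jW=\sum\nolimits_k\Lambda_{jk}(u)\kappa_k(u),
\end{equation}
where $\Lambda(0)$ is twice the Serre pairing of $H^1$ with $H^2$. So the Jacobian ideal of $W$ is $(\kappa)$.

Kuranishi's theorem (see \cite{GoMi}) says the following when $R=L$. Let $B$ be an Artin local $L$-algebra with residue field $L$, and put $\fn=\fg\otimes\fm_B$. Then every Maurer--Cartan element of $\fn$ can be written uniquely as
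\begin{equation}\label{slice}
\exp(\lambda)\cdot a(u),\qquad\text{with $\lambda\in h(\fn^1)$, $u\in p(\fn^1)$ and $\kappa(u)=0$.}
\end{equation}
The proof is an induction over a finite multiplicative filtration of $\fn$ preserved by $d$ and $h$. Thus $W$ is a potential, with no quadratic part.

This defines $\phi(E)$ for all $E$, compatibly with field extension. If $E$ is unobstructed then $\kappa=0$, so $W=0$. This proves Theorem \ref{charzero}(c).

For (a), uniqueness is Remark \ref{ring}(c). For existence, by Noetherian induction we may replace $S$ by a nonempty open subset $Z$ of $S_{\rm red}$. Choose $Z$ smooth and affine, with $H$ free over $R=\cO(Z)$. Then \eqref{kur} gives $W\in\cO(Z)[[u]]$ which specializes to a potential for each $\cE_z$. The Gauss factor is a fixed power of $g$ times $\epsilon$ of a unit on $Z$. So (a) follows from Lemma \ref{van}(b).

\subsection{Extensions}\label{s53}

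It remains to prove \eqref{ks0}. Represent $E,F$ by complexes $P_E,P_F$ such that every class in $\Ext^1(E,F)$ comes from a chain map. The algebra $\fg=\fg(P_E\oplus P_F)$ is graded by weight, as $\fg_-\oplus\fg_0\oplus\fg_+$, where $\fg_+$ consists of maps from $P_E$ to $P_F$. Choose $i,p,h$ separately on each of the four blocks, so that $i$ takes $\Ext^1(E,F)$ to chain maps.

Write $u=(x,y,z)$ for the components in $\Ext^1(E,E)\oplus\Ext^1(F,F)$, $\Ext^1(E,F)$ and $\Ext^1(F,E)$. The series in \eqref{kur} and \eqref{jac} are equivariant, so each of their coefficients in $x,z$ is a polynomial in $y$. The series $W$ has weight zero, and $W(x,0,0)$ is the sum of potentials for $E$ and $F$ in separate variables.

Let $\alpha$ be a point of $\Ext^1(E,F)$. Extending $L$, we may assume it is rational. Then $a(0,\alpha,0)=i(\alpha)$, and $\fg$ with the differential $d+[i(\alpha),-]$ is the algebra $\fg(C_\alpha)$. Put $W_\alpha=W(x,\alpha+y,z)$.

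\begin{lem}\label{twist}
The series $W_\alpha$ is a potential for $C_\alpha$. Its quadratic part $Q_\alpha$ satisfies $\gamma(C_\alpha,\tau)=g(Q_\alpha)\gamma(E\oplus F,\tau)$.
\end{lem}

\begin{proof}
Put $b=a(x,\alpha+y,z)-i(\alpha)$. Since $\Omega(i(\alpha))=0$ and $\CS(i(\alpha))=0$, the Chern--Simons functional of $\fg(C_\alpha)$ takes the value $W_\alpha$ on $b$. The series $\det\Lambda$ has weight zero and nonzero constant term, so it is a unit in $L[y][[x,z]]$. By \eqref{jac}, the Jacobian ideal of $W_\alpha$ is generated by $\kappa(x,\alpha+y,z)$.

For versality, let $B$ be an Artin algebra as above and put
\[
\fn=(\fg_+\otimes B)\oplus\bigl((\fg_0\oplus\fg_-)\otimes\fm_B\bigr).
\]
Giving $\fg_\pm$ filtration degree $\pm1$ and $\fm_B$ degree 2 defines a finite positive multiplicative filtration of $\fn$ preserved by $d$ and $h$. So \eqref{slice} holds for this $\fn$. Maurer--Cartan elements of $\fg(C_\alpha)\otimes\fm_B$ are the same as Maurer--Cartan elements of $\fn$ congruent to $i(\alpha)$ modulo $\fm_B$. By uniqueness in \eqref{slice}, these are the ones with $\lambda\equiv0$ and $u\equiv(0,\alpha,0)$. So the Maurer--Cartan functor of $\fg(C_\alpha)$ is the product of the formal neighbourhood of $\alpha$ in $\{\kappa=0\}$ with a smooth space of gauge transformations. Hence $b$ is versal, and $W_\alpha$ is a potential.

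Put $\delta=[i(\alpha),-]$, $i_\alpha=(1+h\delta)^{-1}i$ and $d_\alpha=p\delta i_\alpha$. By the homological perturbation lemma, $i_\alpha:(H,d_\alpha)\to\fg(C_\alpha)$ is a quasi-isomorphism. It respects the filtrations by weight and induces $i$ on the graded pieces. So \eqref{iota} is the identity map $\det(H,d_\alpha)=\det(H,0)$.

Define a pairing $\langle v,v'\rangle_\alpha=\int i_\alpha(v)i_\alpha(v')$ on $H$. Its Gram matrices are block triangular with respect to weight, with the same diagonal blocks as the Serre pairing of $E\oplus F$. Thus it is perfect, and defines the same element $c(H,0)$ up to squares. It makes $(H,d_\alpha)$ a strict self-dual complex, and induces the Serre pairing of $C_\alpha$ on cohomology. Differentiating \eqref{kur} shows that the linear part of $b$ is $i_\alpha$. Hence $Q_\alpha(v)=\langle v,d_\alpha v\rangle_\alpha$, and the second claim is \eqref{hess}.
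\end{proof}

By Lemma \ref{twist} and Definition \ref{pot},
\[
\Phi(C_\alpha,\tau)=\gamma(E\oplus F,\tau)\,g(Q_\alpha)\phi(C_\alpha)=\gamma(E\oplus F,\tau)\,\phi(W_\alpha)
\]
at every point $\alpha$. Integrating and using Lemma \ref{van}(a),(c) gives \eqref{ks0}. This completes the proof of Theorem \ref{charzero}.

\section{Proof of Theorem \ref{special}}\label{s6}

Fix a lift $\cX$, and apply Theorem \ref{charzero} to its generic fibre.

\begin{dfn}\label{psi}
A \emph{chart} at $E\in\Db(X)$ is an $\fo$-scheme $S$ of finite type, with a smooth morphism $S\to\cM$ given by a family $\cE$, and a point $s\in S(\Fq)$ with $\cE_s\cong E$. We construct charts below. Shrinking $S$, choose a generator $\tau$ of $D(\cE)$, and define $\psi(E)$ by
\begin{equation}\label{defpsi}
\gamma(E,\tau_s)\,\psi(E)=\spe_s\bigl(\Phi(\cE_K,\tau)\bigr).
\end{equation}
\end{dfn}

By Proposition \ref{sp}(c), $\psi(E)$ does not depend on $\tau$. Let $(S',\cE',s')$ be a second chart. Near $(s,s')$, represent $\RHom(\cE,\cE')$ by a finite complex of vector bundles on $S\times S'$. In its scheme of degree zero cocycles, the quasi-isomorphisms form an open subscheme. This is smooth over $S\times_\cM S'$, hence over $S$ and $S'$, and it has an $\Fq$-point over $(s,s')$. So by Proposition \ref{sp}(a), $\psi(E)$ does not depend on the chart.

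Suppose $E$ is regular or zero. Then we may take $S$ smooth over $\fo$. Near $s$ the dimensions of all the groups $\Ext^i(\cE_x,\cE_x)$ are constant: for $i\le0$ by semicontinuity, for $i=1$ by smoothness, and for $i\ge2$ by duality. So we may take $\tau=c(T(\cE))$. By Theorem \ref{charzero}(c), $\Phi(\cE_K,\tau)$ is then the constant $g^{e(T(E))}$, and $\psi(E)=1$.

To prove \eqref{ksq}, we build a chart at $E\oplus F$ with a $\Gm$-action, and apply Proposition \ref{sp}(d).

\subsection{Charts from resolutions}\label{s61}

Fix $E$ and $F$, an ample line bundle $\cO(1)$ on $\cX$, and integers $a<b$ such that the cohomology sheaves of $E$ and $F$ lie in degrees $a+1,\ldots,b$. Put $E_b=E$. For $i=b,b-1,\ldots,a$ choose distinguished triangles
\[
P_E^i[-i]\longrightarrow E_i\longrightarrow E_{i-1},\qquad P_E^i=\cO(-n_i)^{\oplus r_i},
\]
such that $P^i_E\to\mathcal H^i(E_i)$ is surjective and
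\begin{equation}\label{serre}
H^j\bigl(X,E_i(n_i)\bigr)=0\quad\text{for all $j>i$.}
\end{equation}
By induction $E_i$ has no cohomology sheaves in degrees above $i$, so Serre's theorems allow this for any large $n_i$. We do the same for $F$, with the same $n_i$, and with $n_i\gg n_{i+1}$.

The object $E_a$ is a sheaf $N_E$ placed in degree $a$, and $N_E$ is a quotient of $P_E^a$. The object $E$ is represented by the complex
\begin{equation}\label{cx}
N_E\longrightarrow P_E^{a+1}\longrightarrow\cdots\longrightarrow P_E^b,
\end{equation}
and $E_i$ is its quotient complex in degrees at most $i$, for $i\ge a$.

The bundles $P^i_E$ extend to $\cX$. Flat quotients of $P_E^a$, together with differentials as in \eqref{cx}, are parametrized by a closed subscheme of the product of a Quot scheme and an affine space over $\fo$. Let $Y_E$ be the open subscheme on which \eqref{serre} holds and \eqref{cx} is exact in degree $a$, fibrewise.

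Then $Y_E\to\cM$ is smooth. Indeed, giving a point of $Y_E$ is equivalent to giving a point of an open substack of $\cM$, and then choosing the maps $P_E^i[-i]\to E_i$ one after another. By \eqref{serre}, each choice is a section of a perfect complex of Tor-amplitude in degrees $\le0$, so each step is smooth. The remaining conditions are open. Thus $Y_E$ is a chart at $E$.

In the same way we obtain a chart $Y_F$, and using $P_E^i\oplus P_F^i$ we obtain a chart $(Y,\cG,s)$ at $E\oplus F$. Let $\Gm$ act on $Y$ and $\cG$ by scaling the $P_F^i$. Near $s$ the fixed locus $Y^0$ is $Y_E\times Y_F$, and on it $\cG=\cE\oplus\cF$.

Embed the Quot scheme in a Grassmannian and take the standard affine neighbourhood of $s$. This shows that $s$ has arbitrarily small invariant affine neighbourhoods, among invariant ones, which are locally closed in a representation with weights $-1,0,1$. We replace $Y$ by one of these. Then $\Gm$ acts freely on $Y\setminus Y^0$. Shrinking $Y$ in this way does not change the fibres of $\pi:Y^+\to Y^0$ over the remaining fixed points. We choose the sign of the action so that the $P^i_F$ span a subcomplex along $Y^+$.

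\begin{lem}\label{fibre}
For $y\in Y^0$, the fibre $Z_y=\pi^{-1}(y)$ is a vector space over $\kappa(y)$. There is a linear surjection $Z_y\to\Ext^1(\cE_y,\cF_y)$, written $z\mapsto\alpha$, such that $\cG_z$ is the extension $C_\alpha$. Its kernel has dimension $m-(\cE_y,\cF_y)_{\le0}$, where $m$ is locally constant on $Y^0$.
\end{lem}

\begin{proof}
Let $F^\bullet$ be the complex \eqref{cx} for $\cF_y$. Let $E^\bullet$ be the complex $R\to P_E^a\to\cdots\to P_E^b$, where $R$ is the kernel of the quotient $P_E^a\to N_E$ at $y$. It represents $\cE_y$.

A quotient of $P_E^a\oplus P_F^a$ with limit $N_E\oplus N_F$ corresponds to a map $R\to N_F$. Differentials with the given limit correspond to maps $P_E^i\to P_F^{i+1}$ for $i\ge a$. The equations of $Y$ say that together these form a cocycle of degree 1 in $\Hom^\bullet(E^\bullet,F^\bullet)$. So $Z_y$ is the space of such cocycles, and $\cG_z$ is the extension defined by $z$.

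The complex $\RHom(E^\bullet,F^\bullet)$ is built from the pieces $\RHom(E^i,F^j)[i-j]$. The pieces with $j>i$ form a subcomplex $M$, with $H^{\le0}(M)=0$ and $H^1(M)=Z_y$. The quotient $M'$ is an iterated extension of the complexes $\RHom(P_E^i[-i],F_i)$ for $a\le i\le b$, where $F_i$ is the part of $F^\bullet$ in degrees at most $i$. By \eqref{serre}, $H^{>0}(M')=0$. The Euler characteristic $m$ of $M'$ is locally constant. The long exact sequence gives $\Ext^j(\cE_y,\cF_y)\cong H^j(M')$ for $j<0$, and
\[
0\to\Hom(\cE_y,\cF_y)\to H^0(M')\to Z_y\to\Ext^1(\cE_y,\cF_y)\to0.
\]
The lemma follows.
\end{proof}

\subsection{Comparison of the two fibres}\label{s62}

Shrink $Y$ so that $m$ is constant, the line bundles $D(\cE)$ and $D(\cF)$ have generators $\tau'$ and $\tau''$ pulled back from open subsets of $Y_E$ and $Y_F$, and $\RHom(\cE,\cF)$ is represented on $Y^0$ by a finite complex $V$ of free modules. Let $\xi=c(\bH(V,0))$, computed from a basis of $V$ with the differential set to zero. It generates $\det\bH(V)$. Put $e_0=\sum_{i\le1}(-1)^i\rank V^i$ and $\chi=\chi(E,F)$. By Lemma \ref{hyp},
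\begin{equation}\label{const}
\gamma^\flat(V_y,\xi_y)=\mathbf q^{-e_0}g^{2e_0-\chi}=\epsilon(-1)^{e_0}g^{-\chi}.
\end{equation}
This holds at every point $y$ of $Y^0_K$, and also at $y=s$.

By \eqref{decomp}, $\tau'\otimes\tau''\otimes\xi$ generates $D(\cG)$ on $Y^0$, and it has $\Gm$-weight $\pm2\chi$. Extend it to a section $\tau$ on $Y$ of the same weight, and shrink $Y$ so that $\tau$ is a generator. Put $A=\Phi(\cG_K,\tau)\in\cR(Y_K)$.

The class $A$ is a combination of equivariant sheaves. To see this, stratify $(Y\setminus Y^0)_K$ by invariant subvarieties of the form $\Gm\times Z$. On each of these, $\cG$ is pulled back from $Z$. So is $\tau$ up to a square, as its weight is even. By Remark \ref{ring}(c), the restriction of $A$ is pulled back from $Z$. On $Y^0_K$ there is nothing to check. So Proposition \ref{sp}(d) applies:
\begin{equation}\label{braden}
\sum\nolimits_{z\in Z_s(\Fq)}\spe_z(A)=\spe_s\bigl(\pi_!(A|_{Y^+_K})\bigr).
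\end{equation}

Along each fibre $Z_y$, the isomorphism \eqref{iota} identifies $\tau$ with a nowhere vanishing map from $Z_y$ to the line $D(\cG_y)$. As $Z_y$ is a vector space, this map is the constant $\tau_y$. We use this on both sides of \eqref{braden}.

On the left, $Y$ is a chart at each of its $\Fq$-points. So by \eqref{defpsi} and Lemma \ref{fibre}, the left side of \eqref{braden} is
\begin{equation}\label{lhs}
q^{m-(E,F)_{\le0}}\sum\nolimits_{\alpha\in\Ext^1(E,F)}\gamma(C_\alpha,\tau_s)\psi(C_\alpha).
\end{equation}

On the right, let $y\in Y^0_K$. By Lemma \ref{fibre} and \eqref{ks0}, the value of $\pi_!(A|_{Y^+_K})$ at $y$ is
\[
\bL^{m-(\cE_y,\cF_y)_{\le1}}\gamma(\cG_y,\tau_y)\phi(\cE_y)\phi(\cF_y)=\bL^m\gamma^\flat(V_y,\xi_y)\,\Phi(\cE_y,\tau'_y)\Phi(\cF_y,\tau''_y).
\]
By \eqref{const} and Remark \ref{ring}(c), it follows that
\[
\pi_!(A|_{Y^+_K})=\bL^m\epsilon(-1)^{e_0}g^{-\chi}\cdot\Phi(\cE_K,\tau')\boxtimes\Phi(\cF_K,\tau'')\quad\text{in $\cR(Y^0_K)$.}
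\]
Now apply Proposition \ref{sp}(a)--(c), equation \eqref{defpsi}, and \eqref{const} at $y=s$. The right side of \eqref{braden} becomes
\begin{equation}\label{rhs}
\begin{split}
&q^m\gamma^\flat(V_s,\xi_s)\,\gamma(E,\tau'_s)\psi(E)\,\gamma(F,\tau''_s)\psi(F)\\
&\qquad=q^{m-(E,F)_{\le1}}\gamma(E\oplus F,\tau_s)\psi(E)\psi(F).
\end{split}
\end{equation}
Since $(E,F)_{\le0}-(E,F)_{\le1}=\dim\Ext^1(E,F)$, equating \eqref{lhs} and \eqref{rhs} gives \eqref{ksq} for $\tau=\tau_s$. Replacing $\tau$ by $t\tau$ multiplies both sides of \eqref{ksq} by $\epsilon(t)$, so it holds for all $\tau$. This completes the proof of Theorem \ref{special}.

\end{document}
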